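\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\newtheorem{example}[theo]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vol}{\operatorname{vol}}

\title{Discrete volume and the number of lattice triangulations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Throughout, $d\geq 2$, and $A$ is a finite subset of $\R^d$ that spans $\R^d$ affinely. The symbols $|\cdot|$, $\lambda$ and $[\,\cdot\,]$ denote cardinality, Lebesgue measure and convex hull, and logarithms are natural. A \emph{simplex of $A$} is a $d$-simplex with vertices in $A$. A \emph{triangulation of $A$} is a simplicial complex with union $[A]$ whose vertices lie in $A$. It is \emph{full} if every point of $A$ is a vertex. A \emph{lattice polytope} is a $d$-dimensional polytope $P$ with vertices in $\Z^d$, and its triangulations are those of $P\cap\Z^d$. Such a triangulation is \emph{unimodular} if all its $d$-simplices have volume $1/d!$. We write
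$$
N(P)\geq N_{\rm f}(P)\geq N_{\rm u}(P)
$$
for the numbers of all, of full, and of unimodular triangulations of $P$, and we put $Q_n=[0,n]^d$.

We recall two classical facts. The first is that a triangulation of a lattice polytope $P$ has at most $d!\,\lambda(P)$ full-dimensional simplices. Applied to a full triangulation, this gives the inequality $|P\cap\Z^d|\leq d!\,\lambda(P)+d$ of Blichfeldt \cite{Bli21}. The second is the theorem of Ajtai, Chv\'atal, Newborn and Szemer\'edi \cite{ACNS82} that a finite planar set $A$ has at most $C^{|A|}$ triangulations, where $C$ is an absolute constant.

Motivated by Viro's construction of real algebraic hypersurfaces, Orevkov \cite{Ore99} raised the following question in 1999.

\begin{prob}[Orevkov]
\label{problem}
For fixed $d$, what are the asymptotics of $\log N(Q_n)$ as $n\to\infty$?
\end{prob}

The elementary estimates are
\begin{equation}
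\label{elementary}
a_d\,n^d\leq \log N(Q_n)\leq b_d\,n^d\log n\qquad(n\geq 2)
\end{equation}
with $a_d,b_d>0$. The upper bound holds because a triangulation selects at most $d!\,n^d$ simplices from a list of polynomial length. Orevkov showed that the lower bound gives the right order for $d=2$. Anclin \cite{Anc03} used the midpoints of edges to prove $N_{\rm u}(Q_n)\leq 8^{n^2}$ in the plane, and Kaibel and Ziegler \cite{KaZ03} studied the planar limit of $n^{-2}\log N_{\rm u}(Q_n)$.

For $d\geq 3$ we know of no earlier improvement on the order of the upper bound in \eqref{elementary}. There are two related exponential bounds. A \emph{regular} triangulation is determined by its Gelfand--Kapranov--Zelevinsky vector \cite{GKZ94}, so the number of regular triangulations of $P$ is at most exponential in $\lambda(P)$. Adiprasito and Benedetti \cite{AdB20} proved that the number of \emph{combinatorial types} of triangulations of convex polytopes is at most exponential in the number of simplices. Their bound does not count the ways of placing a given type on the lattice.

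The natural generalizations of the planar theorem are false. Nevo, Santos and Wilson \cite{NSW16} found sets $A\subset\R^3$ with $2^{\Omega(|A|^{3/2})}$ triangulations. Dujmovi\'c, Morin and Sheffer \cite{DMS14} showed that grids of dimension at least four carry superexponentially many crossing-free graphs.

B\"or\"oczky, Matolcsi, Ruzsa, Santos and Serra \cite{BMRSS18} measure a finite set by the number of simplices in a triangulation instead of by its cardinality, and they obtain global estimates by adding over the cells of a subdivision. For $d\geq3$ that number depends on the triangulation. We work with the following quantity, which is an upper bound for it:
$$
v(A)=\frac{\lambda([A])}{\min\{\lambda(\sigma):\ \sigma\mbox{ is a simplex of }A\}}.
$$
A \emph{packing} of $A$ is a set of simplices of $A$ with pairwise disjoint interiors. Every packing has at most $v(A)$ members, and every triangulation is determined by the packing of its $d$-simplices. Our main result says that this discrete volume controls the number of packings. Here and below,
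$$
p=d(d+1).
$$

\begin{theo}
\label{main}
If $1\leq t\leq v(A)$, then the number of packings of $A$ with at most $t$ simplices is at most
$$
\left(\frac{5p\,v(A)}{t}\right)^{4pt}.
$$
In particular, $A$ has at most $(5p)^{4p\,v(A)}$ triangulations, and every lattice polytope $P\subset\R^d$ satisfies
\begin{equation}
\label{latticebound}
\log N(P)\leq 4p\log(5p)\cdot d!\,\lambda(P).
\end{equation}
\end{theo}

Thus the factor $\log n$ in \eqref{elementary} can be removed in every dimension. The proof follows the plan of \cite{ACNS82}: a large family must contain many conflicting pairs, and this limits the number of conflict-free subfamilies. In place of the crossing lemma we prove an estimate for overlapping simplices (Lemma~\ref{overlap}). The counting step is a weighted form of the method of Kleitman and Winston \cite{KlW82} (see also Samotij \cite{Sam15}).

The following well-known example shows that the factor $4p\log(5p)$ in \eqref{latticebound} cannot be replaced by anything smaller than $\log d$.

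\begin{example}
Let $P$ be the product of a unimodular $(d-1)$-simplex and $[0,h]$, so that $d!\,\lambda(P)=dh$. Start from the bottom facet and raise its $d$ vertices to the top, one vertex by one unit at a time. Each step sweeps out a unimodular simplex, and different orders of the steps give different triangulations. Hence $N_{\rm u}(P)\geq (dh)!/(h!)^d=d^{\,dh-o(h)}$ as $h\to\infty$.
\end{example}

Our second result answers Problem~\ref{problem} with an asymptotic formula. For all triangulations and for full ones, the constant does not depend on the shape of the polytope.

\begin{theo}
\label{limit}
There are finite constants $c_d$, $c_d^{\rm f}$ and $c_d^{\rm u}$ such that, for every lattice polytope $P\subset\R^d$,
$$
\lim_{n\to\infty}\frac{\log N(nP)}{n^d}=c_d\,\lambda(P),\qquad
\lim_{n\to\infty}\frac{\log N_{\rm f}(nP)}{n^d}=c_d^{\rm f}\,\lambda(P),
$$
and
$$
\lim_{n\to\infty}\frac{\log N_{\rm u}(Q_n)}{n^d}=c_d^{\rm u}.
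$$
\end{theo}

So $\log N$, which involves no choice of a triangulation, behaves as a volume on large dilates in every dimension. We do not find the exact values of the constants; as far as we know, they are unknown even for $d=2$. We do determine them up to a factor exponential in $d$.

\begin{theo}
\label{constants}
The constants of Theorem~\ref{limit} satisfy
$$
\frac{\log 2}{2^{d+1}}\cdot d!\;\leq\; c_d^{\rm u}\;\leq\; c_d^{\rm f}\;\leq\; c_d\;\leq\; 4p\log(5p)\cdot d!.
$$
\end{theo}

For comparison, the Gelfand--Kapranov--Zelevinsky vector of a triangulation of $Q_n$ consists of $(n+1)^d$ nonnegative integers with sum $(d+1)!\,n^d$. Hence $Q_n$ has at most $(e+e(d+1)!)^{(n+1)^d}$ regular triangulations. For large $d$, Theorem~\ref{constants} shows that these form an exponentially small proportion of all triangulations.

Finally, the exponential bound extends to coarser subdivisions and to mixed subdivisions. A \emph{lattice subdivision} of $P$ is a polytopal subdivision with vertices in $\Z^d$. In a fine mixed subdivision of $A+B$, each cell is recorded as the sum of a simplex with vertices in $A$ and a simplex with vertices in $B$. See De Loera, Rambau and Santos \cite{LRF10} for details.

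\begin{coro}
\label{subdivisions}
There is a constant $C_d$ with the following properties.
\begin{description}
\item{(a)} Every lattice polytope $P\subset\R^d$ has at most $\exp(C_d\,\lambda(P))$ lattice subdivisions.
\item{(b)} If the finite sets $A,B\subset\Z^d$ both span $\R^d$ affinely, then $A+B$ has at most $\exp(C_d\,\lambda([A+B]))$ fine mixed subdivisions.
\end{description}
\end{coro}

\section{Proof of Theorem~\ref{main}}
\label{secmain}

We use two standard ways of adding a point $y$ to a triangulation $T$ of a polytope $C$, which may be lower dimensional or empty (see \cite[Section~4.3]{LRF10}).

If $y\notin C$, a simplex $G\in T$ is called \emph{visible} if $[x,y]\cap C=\{x\}$ for all $x\in G$. \emph{Placing} $y$ means adding to $T$ the vertex $y$ and the simplices $[G,y]$ with $G$ visible. The result is a triangulation of $[C,y]$.

If $y\in C$ is not a vertex of $T$, the \emph{stellar subdivision} at $y$ replaces each simplex containing $y$ by the cones from $y$ over those of its faces that do not contain $y$. All other simplices are kept.

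If $C$ is $d$-dimensional, both operations increase the number of $d$-simplices.

For the rest of this section, let $\vol$ be the multiple of Lebesgue measure for which the smallest simplex of $A$ has volume one. We put
$$
V=\vol[A]=v(A),\qquad u=V/t\geq 1.
$$
The first lemma is Blichfeldt's argument, which bounds a number of points by the number of simplices in a triangulation.

\begin{lemma}
\label{points}
If a convex body $K$ contains a simplex of $A$, then $|K\cap A|\leq \vol K+d$.
\end{lemma}

\begin{proof}
Start from that simplex and add the other points of $K\cap A$ one at a time by the two operations above. We obtain a triangulation with at least $|K\cap A|-d$ full-dimensional simplices. They lie in $K$, and each has volume at least one.
\end{proof}

\begin{lemma}
\label{slab}
Let $K$ be a convex body, and let $\beta$ be an affine function such that the interval $\beta(K)$ has length $\ell>0$. Then
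$$
\vol\{x\in K:\ 0\leq\beta(x)\leq 1\}\leq \frac{d\,\vol K}{\ell}.
$$
\end{lemma}

\begin{proof}
Let $\varphi(s)$ be the $(d-1)$-dimensional measure of $K\cap\{\beta=s\}$, normalized so that $\int_I\varphi=\vol(K\cap\beta^{-1}(I))$ for every interval $I$. Let $s$ be interior to $\beta(K)$. Then $K$ contains the two cones over $K\cap\{\beta=s\}$ whose apexes are a minimizer and a maximizer of $\beta$ on $K$. Their total volume is $\varphi(s)\ell/d$. Therefore $\varphi(s)\leq d\vol(K)/\ell$, and we integrate over $[0,1]$.
\end{proof}

These two lemmas imply that only few simplices overlap a given one substantially. It is essential that the bound does not depend on $V$.

\begin{lemma}
\label{few}
Let $\sigma$ be a simplex of $A$, let $w\geq\vol\sigma$, and let $0<\theta\leq 1$. The number of simplices $\tau$ of $A$ with $\vol\tau\leq w$ and $\vol(\sigma\cap\tau)\geq\theta$ is at most
$$
\left(4pw^2/\theta\right)^p.
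$$
\end{lemma}

\begin{proof}
Let $\beta_0,\ldots,\beta_d$ be the barycentric coordinates with respect to $\sigma$, and let $\tau$ be as in the statement. We have $0\leq\beta_i\leq1$ on $\sigma\cap\tau$. So the interval $\beta_i(\tau)$ meets $[0,1]$, and by Lemma~\ref{slab} its length is at most $dw/\theta$. It follows that $\tau$ is contained in
$$
K=\{x\in\R^d:\ \beta_i(x)\geq -dw/\theta\mbox{ for }i=0,\ldots,d\}.
$$
The simplex $K$ contains $\sigma$ and is homothetic to it with ratio $r=1+pw/\theta$. Since $w\geq 1$, we have $d\leq r\leq 2pw/\theta$. Lemma~\ref{points} now gives
$$
|K\cap A|\leq r^dw+d\leq 2w\,(2pw/\theta)^d\leq\left(4pw^2/\theta\right)^d.
$$
As $\tau$ is determined by $d+1$ points of $K\cap A$, the lemma follows.
\end{proof}

In order to treat simplices of all volumes at once, we give a simplex $\sigma$ of $A$ the weight
$$
\omega(\sigma)=\frac{\omega_0}{(\vol\sigma)^{2p+2}},\qquad\mbox{where}\qquad
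\omega_0=\frac{1}{8u\,(128p^2u)^{p}}.
$$
For a set $U$ of simplices of $A$, let $\omega(U)=\sum_{\sigma\in U}\omega(\sigma)$. For $\sigma\in U$, let
$$
\Gamma_U(\sigma)=\{\tau\in U:\ \vol(\sigma\cap\tau)>0\}.
$$
Note that $\sigma\in\Gamma_U(\sigma)$.

Suppose that $\omega(U)=\Lambda t$. Comparing volumes alone would give a simplex $\sigma$ for which $\omega(\Gamma_U(\sigma))$ grows linearly in $\Lambda$, and this would only reproduce \eqref{elementary}. The next lemma gains a power of $\Lambda$, because by Lemma~\ref{few} most overlaps are small. Sorting the terms of a second moment by the size of the overlap is familiar from C\'ordoba's work on the Kakeya maximal function \cite{Cor77}.

\begin{lemma}
\label{overlap}
If $\omega(U)=\Lambda t$ with $\Lambda\geq 1$, then there is a $\sigma\in U$ with
$$
\omega(\Gamma_U(\sigma))\geq 4p\,\Lambda^{1+\frac1p}.
$$
\end{lemma}

\begin{proof}
Put $m=\omega(U)$ and $D=\max_{\sigma\in U}\omega(\Gamma_U(\sigma))$. The function $f=\sum_{\sigma\in U}\omega(\sigma){\bf 1}_\sigma$ vanishes outside $[A]$. Its integral with respect to $\vol$ is at least $m$, since every simplex has volume at least one. By the Cauchy--Schwarz inequality,
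\begin{equation}
\label{secondmoment}
\sum_{\sigma,\tau\in U}\omega(\sigma)\,\omega(\tau)\vol(\sigma\cap\tau)=\int f^2\geq\frac{m^2}{V}=\frac{m\Lambda}{u}.
\end{equation}
We split this sum at the threshold
$$
\theta=\frac1{8pu\,\Lambda^{1/p}}\leq 1.
$$
The pairs with $\vol(\sigma\cap\tau)<\theta$ contribute at most $\theta mD$.

By symmetry, the remaining pairs contribute at most
$$
2\sum_{\sigma\in U}\omega(\sigma)\sum_{\tau\in U_\sigma}\omega(\tau)\vol\tau,
$$
where $U_\sigma$ consists of the $\tau\in U$ with $\vol\tau\geq\vol\sigma$ and $\vol(\sigma\cap\tau)\geq\theta$. Fix $\sigma$ and an integer $j\geq0$, and consider the $\tau\in U_\sigma$ with $2^j\leq\vol\tau<2^{j+1}$. If there is any, then $\vol\sigma\leq 2^{j+1}$. Hence Lemma~\ref{few} with $w=2^{j+1}$ shows that there are at most $(16p/\theta)^p\,2^{2pj}$ of them. Each satisfies $\omega(\tau)\vol\tau\leq\omega_0\,2^{-(2p+1)j}$. Therefore
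$$
\sum_{\tau\in U_\sigma}\omega(\tau)\vol\tau\leq\omega_0\left(\frac{16p}{\theta}\right)^p\sum_{j\geq0}2^{-j}
=2\omega_0\,(128p^2u)^p\Lambda=\frac{\Lambda}{4u}.
$$
So the pairs with $\vol(\sigma\cap\tau)\geq\theta$ contribute at most $m\Lambda/(2u)$. Now \eqref{secondmoment} yields $\theta mD\geq m\Lambda/(2u)$, that is,
$$
D\geq\frac{\Lambda}{2u\theta}=4p\,\Lambda^{1+\frac1p}.\qedhere
$$
\end{proof}

Next we count packings with weights. Let
$$
Z(U)=\sum_{I}\ \prod_{\sigma\in I}\omega(\sigma),
$$
where $I$ runs over all packings contained in $U$, including the empty one.

\begin{lemma}
\label{partition}
Every set $U$ of simplices of $A$ satisfies $Z(U)\leq e^{(2p+1)t}$.
\end{lemma}

\begin{proof}
Define
$$
g(s)=\begin{cases}1&\mbox{if }0\leq s\leq t,\\ (s/t)^{-1-\frac1{2p}}&\mbox{if }s>t,\end{cases}
\qquad\qquad \Phi(m)=\int_0^m g(s)\,ds.
$$
Then $\Phi(m)\leq(2p+1)t$ for all $m\geq0$. Since $g$ is nonincreasing,
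\begin{equation}
\label{concave}
\Phi(m-a)\leq\Phi(m)-a\,g(m)\qquad\mbox{for }0\leq a\leq m.
\end{equation}
We prove by induction on $|U|$ that $Z(U)\leq e^{\Phi(m)}$, where $m=\omega(U)$.

If $m\leq t$, which covers the case $U=\emptyset$, then
$$
Z(U)\leq\prod_{\sigma\in U}(1+\omega(\sigma))\leq e^m=e^{\Phi(m)}.
$$

Now let $m=\Lambda t$ with $\Lambda>1$, and take the simplex $\sigma$ given by Lemma~\ref{overlap}. Put $a=\omega(\sigma)$, $D=\omega(\Gamma_U(\sigma))$ and $x=g(m)=\Lambda^{-1-\frac1{2p}}$. We separate the packings that contain $\sigma$ from those that do not. The induction hypothesis and \eqref{concave} give
\begin{equation}
\label{branch}
Z(U)=Z(U\setminus\{\sigma\})+a\,Z(U\setminus\Gamma_U(\sigma))\leq e^{\Phi(m)}\left(e^{-ax}+a\,e^{-Dx}\right).
\end{equation}
As $0\leq ax\leq 1$, we have $e^{-ax}\leq1-ax/2$. On the other hand,
$$
Dx\geq 4p\,\Lambda^{\frac1{2p}}\geq 4p+2\log\Lambda,
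$$
and hence $e^{-Dx}\leq e^{-4p}\Lambda^{-2}\leq x/2$. Thus the last factor in \eqref{branch} is at most one, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $I$ be a packing with $s$ simplices, $1\leq s\leq t$. Their volumes add up to at most $V$, so the inequality between the arithmetic and geometric means gives
$$
\prod_{\sigma\in I}\vol\sigma\leq(V/s)^s=u^s(t/s)^s\leq(eu)^t.
$$
Consequently
$$
\prod_{\sigma\in I}\omega(\sigma)\geq\omega_0^{\,t}\,(eu)^{-(2p+2)t},
$$
and this also holds for $I=\emptyset$. We apply Lemma~\ref{partition} to the set of all simplices of $A$. It shows that the number of packings with at most $t$ simplices is at most $M^t$, where
$$
M=e^{2p+1}\,\omega_0^{-1}\,(eu)^{2p+2}=8e^3\,(128e^4p^2)^p\,u^{3p+3}.
$$
Since $p\geq6$, we have $8e^3\leq(5/2)^p$, $320e^4\leq625p^2$ and $3p+3\leq 4p$. Hence $M\leq(5pu)^{4p}$, as required.

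Taking $t=V$ counts all packings. For a lattice polytope $P$, every simplex of $P\cap\Z^d$ has Lebesgue measure at least $1/d!$. So $v(P\cap\Z^d)\leq d!\,\lambda(P)$, and \eqref{latticebound} follows.
\end{proof}

\section{Proof of Theorem~\ref{limit}}
\label{seclimit}

In the plane, full triangulations of adjacent polygons always fit together. For $d\geq3$ they need not, so we leave a thin layer around each piece and fill it by placing. For a triangulation $T$ and a set $F$, we write $T|_F$ for the complex of the simplices of $T$ that lie in $F$.

\begin{lemma}
\label{restrict}
Let $T$ be a triangulation of a polytope $C$, and let $T'$ arise from $T$ by placing a point $y\notin C$. Let $F$ be a face of a polytope that contains $C$ and $y$. If $y\notin F$, then $T'|_F=T|_F$. If $y\in F$, then $T'|_F$ arises from $T|_F$ by placing $y$.
\end{lemma}

\begin{proof}
The first statement holds because every new simplex contains $y$. For the second, note that $C\cap F$ is a face of $C$, and hence it is triangulated by $T|_F$. Let $G\in T|_F$. The segments from $G$ to $y$ lie in $F$. So $G$ is visible with respect to $C$ if and only if it is visible with respect to $C\cap F$.
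\end{proof}

\begin{lemma}
\label{glue}
Let $P_1,\ldots,P_r$ be distinct $d$-cells of a lattice subdivision of $P$, and let $R_i\subset{\rm int}\,P_i$ be lattice polytopes. Then
$$
N(P)\geq\prod_{i=1}^rN(R_i)\qquad\mbox{and}\qquad N_{\rm f}(P)\geq\prod_{i=1}^rN_{\rm f}(R_i).
$$
\end{lemma}

\begin{proof}
Fix a linear order on the vertices of the subdivision, and choose any triangulation $T_i$ of each $R_i$. We triangulate $P_i$ by starting from $T_i$ and placing the vertices of $P_i$ in the given order. This is possible because a vertex of $P_i$ lies outside the convex hull of $R_i$ and the other vertices. The remaining $d$-cells are triangulated in the same way, starting from the empty complex.

A proper face $F$ of a $d$-cell is disjoint from every $R_i$. By Lemma~\ref{restrict}, the triangulation induced on $F$ is the one obtained by placing the vertices of $F$ in order. It therefore does not depend on the cell. So the pieces form a triangulation of $P$. It contains every $T_i$, and the first inequality follows.

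If the $T_i$ are full, we go on to make stellar subdivisions at all unused lattice points of $P$. These points lie outside $\bigcup_iR_i$, so no simplex of any $T_i$ is changed. This proves the second inequality.
\end{proof}

We now prove the statement on $N$. The proof for $N_{\rm f}$ is the same word for word. Define
$$
c_d=\sup_{L\geq1}\frac{\log N(Q_L)}{(L+2)^d},
$$
where $L$ runs over the positive integers. This is finite by Theorem~\ref{main}.

\begin{lemma}
\label{liminf}
Every lattice polytope $P$ satisfies
$$
\liminf_{n\to\infty}\,n^{-d}\log N(nP)\geq c_d\,\lambda(P).
$$
\end{lemma}

\begin{proof}
Fix $L$. Let $X$ consist of the vertices of $nP$ and the points of the grid $(L+2)\Z^d$ in $nP$. The Delaunay subdivision of $X$ is a lattice subdivision of $nP$.

Consider a cube of the grid whose closed circumscribed ball lies in the interior of $nP$. This ball contains no point of $X$ apart from the vertices of the cube, so the cube is a cell of the Delaunay subdivision. There are $(\lambda(P)+o(1))\,n^d/(L+2)^d$ such cubes, and each contains a lattice translate of $Q_L$ in its interior. Lemma~\ref{glue} yields
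$$
\liminf_{n\to\infty}\,n^{-d}\log N(nP)\geq\lambda(P)\,\frac{\log N(Q_L)}{(L+2)^d}.
$$
We take the supremum over $L$.
\end{proof}

For the reverse inequality, we may assume that $P\subset{\rm int}\,Q_h$ for some integer $h$. Lift the vertices of $P$ to height $0$ and those of $Q_h$ to height $1$. The lower faces of the convex hull of the lifted points project to a lattice subdivision of $Q_h$, whose $d$-cells are $P_1=P$ and, say, $P_2,\ldots,P_r$.

Let $z_i$ be the sum of $d+1$ affinely independent vertices of $P_i$. Then $z_i$ is a lattice point in the interior of $(d+1)P_i$, and hence
$$
z_i+nP_i\subset{\rm int}\,\big((n+d+1)P_i\big).
$$
We apply Lemma~\ref{glue} to the subdivision dilated by $n+d+1$. Together with the definition of $c_d$, it gives
$$
\sum_{i=1}^r\log N(nP_i)\leq\log N\big(Q_{(n+d+1)h}\big)\leq c_d\,\big((n+d+1)h+2\big)^d.
$$
Using Lemma~\ref{liminf} for $P_2,\ldots,P_r$, we conclude that
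$$
\limsup_{n\to\infty}\,n^{-d}\log N(nP)\leq c_d\Big(h^d-\sum_{i=2}^r\lambda(P_i)\Big)=c_d\,\lambda(P).
$$

It remains to treat unimodular triangulations. Placing does not preserve unimodularity, so here we use prisms and reflections.

\begin{lemma}
\label{monotone}
We have $N_{\rm u}(Q_{m+1})\geq N_{\rm u}(Q_m)$ for all $m\geq1$.
\end{lemma}

\begin{proof}
It suffices to extend a unimodular triangulation of a box to the box that is one unit longer in the direction of a coordinate vector $e$. Order the lattice points of the facet with exterior normal $e$. For each $(d-1)$-simplex $[a_1,\ldots,a_d]$ in that facet, with its vertices listed in order, add the simplices
$$
[a_1,\ldots,a_j,\ a_j+e,\ldots,a_d+e],\qquad j=1,\ldots,d.
$$
They are unimodular, and they form the staircase triangulation of the prism over $[a_1,\ldots,a_d]$. Since the order is global, the triangulations of neighboring prisms agree on their common faces.
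\end{proof}

Let $b(n)$ be the number of triangulations of $\partial Q_n$ that are induced by unimodular triangulations of $Q_n$. If $d=2$, then $b(n)=1$. If $d\geq3$, Theorem~\ref{main} applied to the $2d$ facets gives $\log b(n)=O(n^{d-1})$. Choose a family ${\cal F}$ of at least $N_{\rm u}(Q_n)/b(n)$ unimodular triangulations of $Q_n$ that all agree on $\partial Q_n$.

Divide $Q_{kn}$ into $k^d$ cubes of side $n$. Consider the folding map that replaces each coordinate by its distance from $2n\Z$. On each of the cubes it is a lattice-preserving isometry onto $Q_n$. For each cube, pull back an arbitrary member of ${\cal F}$ by this map. The pieces agree on common faces, so $N_{\rm u}(Q_{kn})\geq|{\cal F}|^{k^d}$. Taking $k=\lfloor m/n\rfloor$ and using Lemma~\ref{monotone}, we obtain
$$
\liminf_{m\to\infty}\frac{\log N_{\rm u}(Q_m)}{m^d}\geq\frac{\log N_{\rm u}(Q_n)-\log b(n)}{n^d}
$$
for every $n$. Letting $n\to\infty$ shows that the lower limit of $n^{-d}\log N_{\rm u}(Q_n)$ is at least the upper limit. So the limit exists, and it is finite by Theorem~\ref{main}. \qed

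\section{Proof of Theorem~\ref{constants}}

The inequalities $c_d^{\rm u}\leq c_d^{\rm f}\leq c_d$ are clear, and the upper bound on $c_d$ follows from \eqref{latticebound}. For the lower bound, we cut $Q_n$ into products of two simplices and make independent choices in the products. A similar use of products and vertex colorings appears in Orden and Santos \cite{OrS03}.

Put $k=\lfloor d/2\rfloor$ and $l=\lceil d/2\rceil$. Let $e_0,\ldots,e_k$ and $f_0,\ldots,f_l$ be the standard bases of $\R^{k+1}$ and $\R^{l+1}$, and let
$$
\Pi=[e_0,\ldots,e_k]\times[f_0,\ldots,f_l],\qquad F=[e_0,\ldots,e_k]\times[f_0,\ldots,f_k].
$$
Thus $F=\Pi$ if $d$ is even, and $F$ is a facet of $\Pi$ if $d$ is odd.

\begin{lemma}
\label{two}
The vertex set of $\Pi$ has two triangulations $T_0$ and $T_1$ that differ on $F$ and agree on every proper face of $\Pi$ other than $F$.
\end{lemma}

\begin{proof}
For $i=0,\ldots,k$, let $x_i=(e_i,f_i)$ and $y_i=(e_i,f_{i+1})$, with indices taken modulo $k+1$. Up to a scalar, the only affine dependence among these $2k+2$ points is $\sum_ix_i=\sum_iy_i$. Hence their convex hull $C$ has dimension $2k=\dim F$, and all proper faces of $C$ are simplices.

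The polytope $C$ has two different triangulations. One consists of the simplices obtained by omitting some $x_i$, and the other of those obtained by omitting some $y_i$. Extend both by placing the remaining vertices of $\Pi$ in the same order, and call the results $T_0$ and $T_1$. They differ on $C\subset F$.

Let $G\neq F$ be a proper face of $\Pi$. Then $G$ does not contain $F$, and therefore it does not contain $C$. So $C\cap G$ is a simplex or is empty, and the two triangulations of $C$ agree on it. Lemma~\ref{restrict} now gives $T_0|_G=T_1|_G$.
\end{proof}

For $m\in\{k,l\}$, let $K_m$ be the standard triangulation of $[0,n]^m$. Its $m$-simplices are the convex hulls of the lattice paths that make one positive unit step in each coordinate direction. There are $m!\,n^m$ of them, and they are unimodular. Color each lattice point by the sum of its coordinates modulo $m+1$. Then every $m$-simplex of $K_m$ has exactly one vertex of each color.

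The products $\sigma\times\tau$, where $\sigma$ is a $k$-simplex of $K_k$ and $\tau$ is an $l$-simplex of $K_l$, are the $d$-cells of a subdivision of $Q_n$. The colors define an affine isomorphism from each of them onto $\Pi$, and these isomorphisms agree on common faces. Let $\tau'$ be the face of $\tau$ with colors $0,\ldots,k$, so that $\sigma\times\tau'$ corresponds to $F$. Each $\tau'$ lies in at most two $l$-simplices of $K_l$. Hence there are at least $k!\,l!\,n^d/2$ different pairs $(\sigma,\tau')$.

Choose $\varepsilon(\sigma,\tau')\in\{0,1\}$ for each pair, and triangulate $\sigma\times\tau$ by the copy of $T_{\varepsilon(\sigma,\tau')}$. Suppose that two different cells meet. Their common face corresponds to a proper face $G$ of $\Pi$. If $G\neq F$, the two triangulations agree on it by Lemma~\ref{two}. If $G=F$, the two cells have the same pair $(\sigma,\tau')$, and again the triangulations agree. So we obtain a triangulation of $Q_n$.

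This triangulation is unimodular, because every full-dimensional simplex spanned by vertices of a product of two unimodular simplices is unimodular (see \cite[Section~6.2]{LRF10}). Different choices of $\varepsilon$ give different triangulations. Since $k!\,l!=d!/\binom{d}{k}\geq d!/2^d$, we conclude that
$$
\log N_{\rm u}(Q_n)\geq\frac{k!\,l!}{2}\,n^d\log 2\geq\frac{\log2}{2^{d+1}}\,d!\,n^d.\eqno\qedsymbol
$$

\section{Proof of Corollary~\ref{subdivisions}}

For (a), order the lattice points of $P$. Given a lattice subdivision, triangulate each cell by placing its vertices in this order. By Lemma~\ref{restrict}, this yields a triangulation $T$ of $P$ that refines the subdivision.

The subdivision is determined by $T$ together with the set of those $(d-1)$-simplices of $T$ that lie in the boundary of a $d$-cell. Indeed, after removing these simplices from $P$, the connected components of what remains are the interiors of the $d$-cells. As $T$ has at most $(d+1)!\,\lambda(P)$ simplices of dimension $d-1$, the number of lattice subdivisions is at most $2^{(d+1)!\,\lambda(P)}N(P)$. Now (a) follows from \eqref{latticebound}.

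For (b), we use the Cayley trick \cite{HRS00}: the fine mixed subdivisions of $A+B$ are in bijection with the triangulations of
$$
X=(A\times\{0\})\cup(B\times\{1\})\subset\Z^{d+1}.
$$
The section of $[X]$ at height $s\in[0,1]$ is $(1-s)[A]+s[B]$. For any $a\in A$ and $b\in B$, its translate by $sa+(1-s)b$ lies in $[A+B]$. Hence the $(d+1)$-dimensional volume of $[X]$ is at most $\lambda([A+B])$, and so $v(X)\leq(d+1)!\,\lambda([A+B])$. Theorem~\ref{main} in dimension $d+1$ completes the proof. \qed

\end{document}
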